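\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\setlist{nosep,leftmargin=*}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\ps}{\mathtt{PS}}
\newcommand{\one}{\mathbf{1}}

\title{Universally Feasible Fair Shares for Agents with Arbitrary Entitlements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study what can be promised to agents who divide indivisible goods when both their monotone valuations and their entitlements are arbitrary. A share is universally feasible if it can be given to all agents in every instance. The explicit shares known to have this property require equal entitlements. We give two that do not.

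For the first, order the goods at random and take a prefix of uniformly random length. We show that every agent with entitlement $b$ can receive the $b$-quantile of her value for this prefix. This share is ordinal and self-maximizing. It is also undominated: up to ties, it cannot be raised for any valuation or entitlement. For the second, include each good independently with probability $b$. We show that, for an absolute constant $q>0$, every agent can receive the $q$-quantile of her value for this bundle. In the literature, even the equal-entitlement case of this statement is conditional on the rainbow Erd\H{o}s matching conjecture.

Finally, we show that the first share is reached by letting unsatisfied agents take random goods from the others. One of our lemmas adapts an argument of Fikioris and Tardos for budgeted first-price auctions, which splits on whether a shaded bidding rule exhausts the budget.
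\end{abstract}

\section{Introduction}

Indivisible resources are often divided without money among parties whose claims differ. Partners own different stakes in a firm, and departments pay different amounts toward shared equipment. Their preferences can also be complicated, since some goods substitute for each other while others are useful only together. A common way to define fairness is through a \textit{share}, a value that an agent can compute from her own valuation and entitlement and below which she may complain. Such a promise is meaningful only if it can be kept for everyone at once. A share is \textit{universally feasible} if this is possible for all monotone valuations.

The classical shares fail this test. No positive fraction of the proportional share or of the maximin share is universally feasible \cite{BFHN24}. Babichenko, Feldman, Holzman, and Narayan \cite{BFHN24} therefore asked whether any natural share is. For $n$ equally entitled agents they proposed the $q$-quantile of an agent's value for a random bundle that contains each good with probability $1/n$. They showed that some constant $q$ works if the rainbow Erd\H{o}s matching conjecture holds. Jain, Mizgerd, and Ravichandran \cite{JMR26} obtained an unconditional result after lowering the probability to $1/(250n)$. Feige \cite{Fei25} gave a different answer, the residual maximin share.

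All of these results assume equal entitlements, and the general case does not follow from them. One can split an agent with entitlement $1/2$ into many small clones, but each clone then compares herself with a small random bundle. If goods are complements, that bundle may be worthless even though a random half of the goods is almost always valuable. In this paper we resolve the question for arbitrary entitlements.

One of our lemmas draws on the analysis of budgeted first-price auctions by Fikioris and Tardos \cite{FT23}. They fix a multiplier by which a bidder shades her values and ask whether bidding this way exhausts her budget. If it does, she has done well, because each unit spent bought a known amount of value. If it does not, the budget can be ignored, and what she loses is charged to the payments of the others. There is no money in our problem, but Lemma~\ref{lem:shading} makes this split with an artificial budget, and the auction of Section~\ref{sec:prefix} has a similar split. Our results are the following.

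\begin{itemize}
\item In Section~\ref{sec:prefix}, we introduce the \textit{prefix share} and prove that it is universally feasible (Theorem~\ref{thm:prefix}). Draw a size uniformly from $\{0,\dots,m\}$, where $m$ is the number of goods, and then a uniform bundle of that size. An agent with entitlement $b$ may reject her worst bundles as long as their total probability is below $b$. This resembles a union bound, but the random bundle contains half of the goods on average, so three agents cannot all receive such a bundle. As a consequence, the factor $1/250$ of \cite{JMR26} can be replaced by any constant below $1$, at a suitable constant quantile and for all entitlements (Proposition~\ref{prop:properties}).

\item In Section~\ref{sec:quantile}, we remove this factor altogether. Every agent $i$ can receive the $10^{-8}$-quantile of her value for a bundle that contains each good with probability exactly $b_i$, her entitlement (Theorem~\ref{thm:quantile}). The constant does not depend on the number of agents, the number of goods, or the ratios between entitlements. It is far from the upper bound of $1/e$, and we do not determine the best constant.

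We serve the agents one at a time and price each good by the risk that its removal creates for those still waiting. The agent being served shades the probability of taking each good according to its price, and her budget limits how much she may distort her random bundle.

\item In Section~\ref{sec:imp}, we show that no universally feasible share improves on the prefix share, except in the handling of ties (Theorem~\ref{thm:undominated}). We also show that no constant quantile is feasible if entitlements may vary from good to good (Theorem~\ref{thm:itemwise}).

\item Finally, in Section~\ref{sec:algo}, we give an algorithm for the prefix share. While some agent is unsatisfied, she takes a uniformly random good from the others. If the agents leave an $\epsilon$ fraction of the entitlements unused, this stops after $O(m\log m/\epsilon)$ transfers in expectation (Theorem~\ref{thm:algo}).
\end{itemize}

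\section{Related Work}

Babaioff and Feige \cite{BF22} began the systematic study of shares and singled out feasibility, self-maximization, domination, and efficient computation as goals. Babichenko et al.\ \cite{BFHN24} introduced quantile shares. They proved that $q=1/(2e)$ is feasible under the rainbow Erd\H{o}s matching conjecture and that no $q>1/e$ is. They also gave unconditional results for additive, unit-demand, and matroid-rank valuations. Jain et al.\ \cite{JMR26} raised the conditional constant to $1/e$. Unconditionally, they showed that the $e^{-c}$-quantile is feasible when goods are sampled with probability $c/n$, where $c=1/250$, or $c=1/10$ for large $n$. Their quantile level is optimal for these values of $c$, and our results do not imply theirs at that exact level. They also show that the residual maximin share \cite{Fei25} can be zero when goods are complements.

For arbitrary entitlements, Babaioff, Ezra, and Feige \cite{BEF21} introduced the AnyPrice share and a bidding game in which entitlements are budgets. Ben Uziahu and Feige \cite{BUF23} analyzed this game for submodular agents, and Babaioff and Feige \cite{BF25} compared all feasible shares for additive agents. The value that an agent can secure in a bidding game or a picking sequence is a feasible guarantee for any monotone valuation. It is defined through a game against adaptive opponents, and we know of no result that bounds it below by a random bundle with many agents. For two agents, quantile guarantees from bidding appear in \cite{MKT18}.

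In combinatorial terms, we look for disjoint representatives of increasing families of sets. This subject goes back to Kleitman \cite{Kle68}. The rainbow theorems of Kupavskii \cite{Kup23} and of Keevash, Lifshitz, Long, and Minzer \cite{KLLM21} need a ground set that is a constant factor larger than the union of the representatives. Recent proofs of the Erd\H{o}s matching conjecture \cite{CLZ26,CSW26} take the number of sets to be large in terms of their size, while \cite{BFHN24} need the opposite regime. A proof of the non-rainbow conjecture was announced in \cite{Mis26}, but later papers continue to treat it as open. We use none of these results.

Besides the case split of \cite{FT23}, we borrow several tools. The bids of Section~\ref{sec:prefix} are Shapley values, and their potential is that of Hart and Mas-Colell \cite{HM89}. Potentials built from random subsets also appear in the local search of Filmus and Ward \cite{FW14} and in budget-feasible mechanism design \cite{ABL26}. Lemma~\ref{lem:shading} is a relative of Feige's small-deviation inequality \cite{Fei06}, which \cite{BFHN24} applied to additive valuations and whose sharp form was recently proved in \cite{FHW26,NW26}. We prove our version directly because we need a distribution close to the original one. Tracking conditional failure probabilities and treating endangered agents separately follows Beck \cite{Bec91}, and our algorithm is in the spirit of Moser and Tardos \cite{MT10}.

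\section{Preliminaries and Model}

There are $n$ agents and a set $M$ of $m$ goods. Agent $i$ has an entitlement $b_i>0$, where $\sum_i b_i=1$, and a valuation $v_i:2^M\to\mathbb{R}_{\ge0}$. Valuations are monotone and satisfy $v_i(\emptyset)=0$. An allocation is a partition $(A_1,\dots,A_n)$ of $M$. We write $A+j$ for $A\cup\{j\}$, $A-j$ for $A\setminus\{j\}$, and $H_m$ for the $m$-th harmonic number.

A share $s$ assigns a number $s(v,b)$ to each valuation and entitlement. It is universally feasible if every instance has an allocation with $v_i(A_i)\ge s(v_i,b_i)$ for all $i$. The bundles that agent $i$ \textit{rejects} are
\[
\D_i=\{S\subseteq M : v_i(S)<s(v_i,b_i)\}.
\]
This family is a \textit{down-set}, meaning that it is closed under taking subsets. We state our theorems for arbitrary down-sets.

\subsection{The two benchmarks}

For a random bundle $Y$ and $q\in(0,1]$, the $q$-quantile of $v(Y)$ is $Q=\min\{t:\P[v(Y)\le t]\ge q\}$. It satisfies $\P[v(Y)<Q]<q$.

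Let $X_p$ contain each good independently with probability $p$, and let $\mu_p$ be its distribution. Let $X$ be a uniform bundle whose size is uniform in $\{0,\dots,m\}$, and let $\Lambda$ be its distribution. Then
\[
\Lambda(S)=\frac{1}{(m+1)\binom{m}{|S|}}=\int_0^1\mu_p(S)\,dp .
\]

\begin{definition}
The \textit{prefix share} $\ps(v,b)$ is the $b$-quantile of $v(X)$. The \textit{$q$-quantile share} is the $q$-quantile of $v(X_b)$.
\end{definition}

Both shares depend only on how the agent ranks bundles. For $b=1/n$ the second is the share of \cite{BFHN24}.

\section{Guarantees for the Prefix Share}\label{sec:prefix}

In this section, we prove that the prefix share is universally feasible. We set up a first-price auction with artificial money in which an agent spends her whole budget exactly when she is satisfied.

We start with a single agent. Fix a down-set $\D$ with $M\notin\D$. Her budget is $\theta=\Lambda(\D)$. For a bundle $A$, let
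\[
r(A)=\P[A\cup X\in\D].
\]
The function $r$ is non-increasing and $r(\emptyset)=\theta$. Also, $r(A)=0$ if and only if $A\notin\D$, since $X$ is empty with positive probability. For a multiplier $s\in[0,1]$, let $A_s$ keep each good of $A$ independently with probability $s$. When the agent holds $A$, her bid for good $j$ is
\[
\beta_j(A)=\int_0^1\E\big[r(A_s-j)-r(A_s+j)\big]\,ds .
\]
This bid is non-negative and does not depend on whether $j\in A$.

\begin{lemma}\label{lem:bids}
Fix a bundle $A$.
\begin{enumerate}
\item[(a)] The agent pays $\sum_{j\in A}\beta_j(A)=\theta-r(A)$. This is at most her budget, with equality if and only if $A\notin\D$.
\item[(b)] If she does not exhaust her budget, then her bids for the other goods satisfy $\sum_{j\notin A}\beta_j(A)=1-\theta$.
\end{enumerate}
\end{lemma}

The first part follows by differentiating in the multiplier. For the second, we find an identity that holds at every rejected bundle and average it over the subsets of $A$.

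\begin{proof}
Let $R(s)=\E[r(A_s)]$ and $d_j(s)=\E[r(A_s-j)-r(A_s+j)]$. Since $R$ is multilinear in the probabilities of keeping the goods of $A$, we have $-R'(s)=\sum_{j\in A}d_j(s)$. Integrating over $[0,1]$ gives (a).

For (b), we first show that every $C\in\D$ satisfies
\begin{equation}\label{eq:identity}
r(C)+\sum_{j\notin C}\big(r(C)-r(C+j)\big)=1 .
\end{equation}
Let $h_C(p)=\P[C\cup X_p\in\D]$, so that $r(C)=\int_0^1h_C(p)\,dp$ and $h_C(0)=1$. Multilinearity gives
\[
\sum_{j\notin C}\big(h_C(p)-h_{C+j}(p)\big)=-(1-p)h_C'(p).
\]
The left side of \eqref{eq:identity} is therefore $-\int_0^1\big((1-p)h_C(p)\big)'dp=1$.

If the budget is not exhausted, then $A\in\D$, and so $A_s\in\D$ always. Take the expectation of \eqref{eq:identity} with $C=A_s$. A good $j\in A$ is missing from $A_s$ with probability $1-s$, independently of $A_s-j$. Hence
\[
R(s)+(1-s)\sum_{j\in A}d_j(s)+\sum_{j\notin A}d_j(s)=1 .
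\]
This says that $\sum_{j\notin A}d_j(s)=1+\big((1-s)R(s)\big)'$. Integrating gives $1-R(0)=1-\theta$.
\end{proof}

The bids depend on the allocation, so we still need an allocation in which every good is held by a highest bidder. The next lemma provides a potential for this.

\begin{lemma}\label{lem:potential}
Let $\Phi(A)=\int_0^1\big(\theta-\E[r(A_s)]\big)\frac{ds}{s}$. Then $0\le\Phi(A)\le\theta H_m$, and $\Phi(A+j)-\Phi(A-j)=\beta_j(A)$ for all $A$ and $j$.
\end{lemma}

\begin{proof}
We have $0\le\theta-\E[r(A_s)]\le\theta\,\P[A_s\ne\emptyset]\le\theta(1-(1-s)^m)$, and $\int_0^1(1-(1-s)^m)\frac{ds}{s}=H_m$. For the second claim, $\E[r((A-j)_s)]-\E[r((A+j)_s)]=s\,d_j(s)$.
\end{proof}

We now put the agents together.

\begin{theorem}\label{thm:prefix}
Let $\D_1,\dots,\D_n$ be down-sets with $\sum_i\Lambda(\D_i)<1$. Then some allocation has $A_i\notin\D_i$ for all $i$. In particular, the prefix share is universally feasible for arbitrary entitlements.
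\end{theorem}

\begin{proof}
Let $\theta_i=\Lambda(\D_i)$. Since $\theta_i<1$, we have $M\notin\D_i$. Write $\beta^i$ and $\Phi_i$ for the bids and potential of agent $i$, and take an allocation that maximizes $\sum_i\Phi_i(A_i)$. By Lemma~\ref{lem:potential}, moving a good $j\in A_k$ to agent $i$ changes this sum by $\beta^i_j(A_i)-\beta^k_j(A_k)$. Every good is therefore held by a highest bidder.

An agent who exhausts her budget is satisfied. If agent $i$ does not exhaust hers, Lemma~\ref{lem:bids} gives
\[
1-\theta_i=\sum_{j\notin A_i}\beta^i_j(A_i)\le\sum_{k\ne i}\sum_{j\in A_k}\beta^k_j(A_k)\le\sum_{k\ne i}\theta_k ,
\]
which contradicts $\sum_k\theta_k<1$. For the prefix share we have $\Lambda(\D_i)<b_i$, so the hypothesis holds.
\end{proof}

\begin{remark}
Existence alone also has a short proof by induction on $m$. If agent $i$ rejects the empty bundle, give her a uniformly random good. On the remaining goods, the expected new value of $\theta_i$ is $((m+1)\theta_i-1)/m$, and that of every other $\theta_k$ is $(m+1)\theta_k/m$. Some good therefore keeps the sum below $1$. Finding this good requires evaluating the $\theta_k$. The auction gives an algorithm that evaluates nothing (Section~\ref{sec:algo}).
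\end{remark}

\begin{remark}
Applying the theorem to upward closures gives an extremal inequality. If families $\F_1,\dots,\F_n\subseteq2^M$ have no pairwise disjoint representatives, then $\sum_i\sum_{S\in\F_i}\binom{m}{|S|}^{-1}\le(n-1)(m+1)$. Equality holds for $\F_i=\{S:|S|\ge k_i\}$ whenever $\sum_ik_i=m+1$.
\end{remark}

Next we show how large the prefix share is. We use the following standard inequality \cite{BT87}, which is proved in this form in \cite[Section~2.1]{JMR26}. For every down-set $\D$ and $0<p_0\le p\le1$,
\begin{equation}\label{eq:bt}
\mu_p(\D)\le\mu_{p_0}(\D)^{p/p_0}.
\end{equation}

\begin{proposition}\label{prop:properties}
Fix a valuation $v$ and an entitlement $b$.
\begin{enumerate}
\item[(a)] If $c>0$ and $q\in(0,1)$ satisfy $c\big(1+\frac{q}{\ln(1/q)}\big)\le1$, then $\ps(v,b)$ is at least the $q$-quantile of $v(X_{cb})$.
\item[(b)] If $v(S)=|S|$, then $\ps(v,b)\ge\lfloor bm\rfloor$. If $m\ge\lfloor1/b\rfloor$, then for every $v$ the share is at least the value of the $\lfloor1/b\rfloor$-th best good.
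\item[(c)] The share is self-maximizing: for every reported valuation $v'$, some bundle $S$ with $v'(S)\ge\ps(v',b)$ has $v(S)\le\ps(v,b)$.
\end{enumerate}
\end{proposition}

Part (a) allows $c=0.58$ for the median, $c=0.73$ for $q=1/e$, and $c\to1$ as $q\to0$. For $b=1/n$, the bounds in part (b) are the maximin shares for identical goods and for unit-demand valuations.

\begin{proof}
For (a), let $Q$ be the quantile in the statement and let $\D=\{S:v(S)<Q\}$. Then $\mu_{cb}(\D)<q$, and \eqref{eq:bt} gives
\[
\Lambda(\D)<cb+\int_{cb}^\infty q^{p/(cb)}\,dp=cb\Big(1+\frac{q}{\ln(1/q)}\Big)\le b .
\]
Hence $\ps(v,b)\ge Q$. For (b), we have $\P[|X|<\lfloor bm\rfloor]=\lfloor bm\rfloor/(m+1)<b$. Also, $X$ misses $k$ given goods with probability $1/(k+1)$, which is below $b$ for $k=\lfloor1/b\rfloor$. For (c), the bundles with $v'(S)\ge\ps(v',b)$ have measure more than $1-b$, while those with $v(S)>\ps(v,b)$ have measure at most $1-b$.
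\end{proof}

\section{Guarantees for the Quantile Share}\label{sec:quantile}

In this section, we prove that a constant quantile of $v_i(X_{b_i})$ can be given to every agent. Proposition~\ref{prop:properties} does not reach this benchmark, because it loses a factor $c<1$ in the sampling probability. For an agent who needs almost a $b_i$ fraction of the goods, any such loss is fatal.

We serve the agents one at a time. If an agent took an unconditioned random bundle, the failure probabilities of the others would not change in expectation. She needs an acceptable bundle, however, and conditioning on this makes her take slightly more. With many agents these excesses add up. The first lemma removes the excess with respect to any given prices.

For a distribution $\nu$ on bundles, let $\chi^2(\nu)=\E_{\mu_p}[(d\nu/d\mu_p-1)^2]$, where $p\in(0,1)$ will be clear from context. By the Cauchy--Schwarz inequality, every function $Y$ satisfies
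\begin{equation}\label{eq:cs}
\big|\E_\nu Y-\E_{\mu_p}Y\big|\le\sqrt{\chi^2(\nu)\,\Var_{\mu_p}Y}.
\end{equation}
A product distribution is one that includes the goods independently. For prices $w_j$ we write $w(S)=\sum_{j\in S}w_j$. Throughout, $B=4\cdot10^{-4}$.

\begin{lemma}\label{lem:shading}
Let $0<p\le10^{-3}$, let $\mu_p(\D)\le B/4$, and let $w_j\ge0$ for $j\in M$. There is a product distribution $\nu$, with all marginals at most $p$, such that
\[
\chi^2(\nu)\le1.01B,\qquad\nu(\D)\le0.76B,\qquad\E_\nu[w(S)\mid S\notin\D]\le p\,w(M).
\]
\end{lemma}

The agent shades the probability of each good by a multiplier $\lambda$ times its price, and $B$ is her budget for this distortion. As in \cite[Lemma~4.1]{FT23}, there are two cases. If some multiplier exhausts the budget, then each unit spent saves at least $1/\lambda$ in price, and the total saving pays for the conditioning. If no multiplier does, she can avoid every good that has a positive price.

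\begin{proof}
For $\lambda>0$, let $t_j=\min\{1,\lambda w_j\}$ and let $\nu$ include good $j$ with probability $p(1-t_j)$. Call $p\sum_jt_j^2$ the spending of $\lambda$. It is continuous in $\lambda$ and tends to $0$ as $\lambda\to0$. If some $\lambda$ spends exactly $B$, we use it. Otherwise every $\lambda$ spends less than $B$, and we take $\lambda$ so large that $t_j=1$ whenever $w_j>0$.

In both cases,
\[
1+\chi^2(\nu)=\prod_j\Big(1+\frac{p\,t_j^2}{1-p}\Big)\le e^{B/(1-p)}\le1+1.01B .
\]
Let $\eta=\nu(\D)$. By \eqref{eq:cs}, $\eta\le B/4+\sqrt{1.01B\cdot B/4}\le0.76B$. In particular, $\eta/(1-\eta)\le B$.

If the budget is not exhausted, then $w(S)=0$ with probability $1$ under $\nu$, and we are done. Suppose that it is exhausted. Since $w_j\ge t_j/\lambda$,
\[
p\,w(M)-\E_\nu[w(S)]=p\sum_jt_jw_j\ge\frac{B}{\lambda}.
\]
Goods with $t_j=1$ are never taken, and the others have $w_j=t_j/\lambda$. Therefore
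\[
\Var_\nu[w(S)]\le p\sum_{j:\,t_j<1}w_j^2\le\frac{B}{\lambda^2}.
\]
By Cauchy--Schwarz, conditioning on an event of probability $1-\eta$ raises a mean by at most $\sqrt{\eta/(1-\eta)}$ standard deviations. Here this is at most $\sqrt B\cdot\sqrt B/\lambda$, which is no more than the saving.
\end{proof}

The second lemma shows that the effect of one agent's bundle on another agent is close to linear, so that it can be described by prices.

\begin{lemma}\label{lem:correlation}
Let $p,p'>0$ with $p+p'\le1$, and let $\rho^2=\frac{pp'}{(1-p)(1-p')}$. Let $\D$ be a down-set and let $q=\mu_{p'}(\D)$. Let $f(S)$ be the probability that $Z\in\D$, where $Z$ contains each good of $M\setminus S$ independently with probability $\pi=p'/(1-p)$.
\begin{enumerate}
\item[(a)] For every product distribution $\nu$ with marginals at most $p$, we have $\Var_\nu f\le\rho^2q$.
\item[(b)] We can write $f(S)=q+\sum_jc_j(\one_{j\in S}-p)+g(S)$, where $c_j\ge0$, $\E_{\mu_p}g=0$, and $\E_{\mu_p}g^2\le\rho^4q$.
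\end{enumerate}
\end{lemma}

\begin{proof}
Let $S\sim\nu$ have marginals $y_j\le p$. Then $Z$ has a product distribution with marginals $z_j=\pi(1-y_j)\ge p'$. Since $\D$ is a down-set, $\P[Z\in\D]\le q$, with equality for $\nu=\mu_p$. Expand the indicator of $\D$ as a multilinear polynomial,
\[
\one_{Z\in\D}=\sum_{T\subseteq M}\alpha_T\prod_{j\in T}(\one_{j\in Z}-z_j).
\]
Given $S$, the factors are independent and $\E[\one_{j\in Z}-z_j\mid S]=-\pi(\one_{j\in S}-y_j)$. Hence
\[
f(S)=\sum_{T\subseteq M}\alpha_T(-\pi)^{|T|}\prod_{j\in T}(\one_{j\in S}-y_j).
\]
In each expansion the terms are orthogonal. We claim that
\[
\pi^2y_j(1-y_j)\le\rho^2z_j(1-z_j).
\]
This is equivalent to $\pi y_j(1-\rho^2)\le\rho^2(1-\pi)$. That inequality is an equality at $y_j=p$, and it holds for smaller $y_j$ because $\rho\le1$.

The second moment of the term $T$ of $f$ is thus at most $\rho^{2|T|}$ times that of the term $T$ of the indicator. The latter moments sum to $\P[Z\in\D]\le q$. Summing over $T\neq\emptyset$ proves (a). For (b), take $\nu=\mu_p$ and let $g$ collect the terms with $|T|\ge2$. Finally, $c_j=\E[f\mid j\in S]-\E[f\mid j\notin S]$, and this is non-negative because $f$ is non-decreasing in $S$.
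\end{proof}

We now describe the process. At any time there is a set of remaining goods and a set of waiting agents. We rescale the entitlements of the waiting agents to numbers $p_k$ that sum to $1$. The \textit{risk} of agent $k$ is $q_k=\mu_{p_k}(\D_k)$, computed on the remaining goods. Let $a=10^{-8}$ and define
\[
\psi(q)=\begin{cases}q\ln(q/a)-q+a,&\text{if }q\ge a,\\0,&\text{otherwise,}\end{cases}
\qquad\qquad\Psi=\sum_k\psi(q_k).
\]
We will maintain $\Psi\le4$. Since $\psi(1)>17$, this keeps every risk below $1$.

For two waiting agents $i\ne k$, let
\[
\rho_{ik}^2=\frac{p_ip_k}{(1-p_i)(1-p_k)},\qquad V_i=\sum_{k\ne i}\rho_{ik}^2 .
\]
The number $V_i$ measures how much serving $i$ disturbs the others. We use two elementary facts, which are proved in Appendix~\ref{sec:calc}. First, with at least two waiting agents,
\begin{equation}\label{eq:V}
V_i\ge p_i\qquad\text{and}\qquad\sum_iV_i\le2 .
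\end{equation}
The second inequality is what makes the argument independent of the entitlements. Second, for $q,y\in[0,1]$,
\begin{equation}\label{eq:taylor}
\psi(y)\le\psi(q)+\psi'(q)(y-q)+\frac{(y-q)^2}{\max\{q,a\}},\qquad\text{where }0\le\psi'(q)\le19 .
\end{equation}

\begin{lemma}\label{lem:step}
Suppose that at least two agents are waiting and $\Psi\le4$. Then there are a waiting agent $i$ and a set $S\notin\D_i$ of remaining goods such that $\Psi\le4$ still holds after $i$ leaves with $S$.
\end{lemma}

We serve the agent whose term in $\Psi$ is largest relative to the disturbance she causes. Her departure frees some room in the potential. If this room is large compared to her risk, she can take a random acceptable bundle. Otherwise both her risk and her entitlement are small, and Lemma~\ref{lem:shading} applies.

\begin{proof}
Choose $i$ to maximize $\psi(q_i)/V_i$. By \eqref{eq:V}, $\psi(q_i)\ge\Psi V_i/2$. Let $h=4-\Psi+\psi(q_i)$. Since $\Psi\le4$ and $V_i\le2$,
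\begin{equation}\label{eq:room}
h\ge\psi(q_i)\qquad\text{and}\qquad h\ge(4-\Psi)\frac{V_i}{2}+\Psi\frac{V_i}{2}=2V_i .
\end{equation}

Let $p=p_i$. If $i$ leaves with $S$, the new risk $f_k(S)$ of agent $k$ is the function of Lemma~\ref{lem:correlation} with $p'=p_k$. Let $c_{kj}$ and $g_k$ be as in that lemma. The new potential is $G(S)=\sum_{k\ne i}\psi(f_k(S))\ge0$. By \eqref{eq:taylor},
\begin{equation}\label{eq:G}
G(S)\le4-h+\big(w(S)-p\,w(M)\big)+g(S)+W(S),
\end{equation}
where $M$ now denotes the remaining goods and
\[
w_j=\sum_{k\ne i}\psi'(q_k)c_{kj}\ge0,\qquad g=\sum_{k\ne i}\psi'(q_k)g_k,\qquad W=\sum_{k\ne i}\frac{(f_k-q_k)^2}{\max\{q_k,a\}} .
\]
It suffices to find a distribution on sets outside $\D_i$ under which $\E[G]\le4$.

\medskip\noindent\textit{Case 1: $h\ge8q_i$.} Under $\mu_p$, the price term and $g$ have mean zero, and $\E[W]\le V_i$ by Lemma~\ref{lem:correlation}(a). Since $G\ge0$ and $q_i<1$,
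\[
\E_{\mu_p}[G\mid S\notin\D_i]\le\frac{4-h+V_i}{1-q_i}\le4 .
\]
The last inequality is equivalent to $V_i+4q_i\le h$, and each term on the left is at most $h/2$.

\medskip\noindent\textit{Case 2: $h<8q_i$.} By \eqref{eq:room}, $\psi(q_i)<8q_i$, and so $q_i<e^9a<10^{-4}=B/4$. By \eqref{eq:V} and \eqref{eq:room}, $p\le V_i\le h/2<4q_i<10^{-3}$. Let $\nu$ be the distribution that Lemma~\ref{lem:shading} gives for $\D_i$ and the prices $w_j$. Let $\nu'$ be $\nu$ conditioned on $S\notin\D_i$. We bound the three random terms of \eqref{eq:G} under $\nu'$.

The price term has mean at most $0$, by Lemma~\ref{lem:shading}.

For $g$, note that $\nu'\le\nu/(1-0.76B)$ pointwise, so
\[
\chi^2(\nu')\le\frac{1+1.01B}{(1-0.76B)^2}-1\le2.6B<\frac1{30^2}.
\]
By Lemma~\ref{lem:correlation}(b) and the triangle inequality, $(\E_{\mu_p}g^2)^{1/2}\le19\sum_{k\neq i}\rho_{ik}^2=19V_i$. Hence \eqref{eq:cs} gives $\E_{\nu'}[g]\le\frac{19}{30}V_i$.

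For $W$, we apply Lemma~\ref{lem:correlation}(a) to both $\nu$ and $\mu_p$, and we use \eqref{eq:cs}:
\[
\E_\nu\big[(f_k-q_k)^2\big]=\Var_\nu f_k+(\E_\nu f_k-q_k)^2\le\big(1+\chi^2(\nu)\big)\rho_{ik}^2q_k .
\]
Since $W\ge0$, this gives $\E_{\nu'}[W]\le\frac{1+1.01B}{1-0.76B}V_i\le1.01V_i$.

Adding the three bounds, $\E_{\nu'}[G]\le4-h+2V_i$, which is at most $4$ by \eqref{eq:room}.
\end{proof}

\begin{theorem}\label{thm:quantile}
Let $b_1,\dots,b_n>0$ sum to $1$, and let $\D_1,\dots,\D_n$ be down-sets with $\mu_{b_i}(\D_i)\le10^{-8}$ for all $i$. Then some allocation has $A_i\notin\D_i$ for all $i$. In particular, the $10^{-8}$-quantile share is universally feasible for arbitrary entitlements.
\end{theorem}

\begin{proof}
Initially $\Psi=0$. Apply Lemma~\ref{lem:step} until one agent is waiting. Her rescaled entitlement is $1$, so her risk is $1$ if she rejects the set of all remaining goods and $0$ otherwise. Since $\Psi\le4$, her risk is $0$, and we give her these goods.
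\end{proof}

\begin{remark}
Let $\sigma_i$ be the standard deviation of $v_i(X_{b_i})$. By Chebyshev's inequality, the theorem gives every agent value at least $\E[v_i(X_{b_i})]-10^4\sigma_i$. A union bound over the agents would lose order $\sqrt n$ standard deviations.
\end{remark}

\section{Impossibility Results}\label{sec:imp}

In this section, we examine how far our guarantees can be improved. We first recall the known upper bound on the constant in Theorem~\ref{thm:quantile}.

\begin{theorem}[\cite{BFHN24}]
For $q>1/e$, the $q$-quantile share is not universally feasible, even with equal entitlements.
\end{theorem}

\begin{proof}
Take $n$ agents and $n-1$ goods, and let every agent have value $1$ for each non-empty bundle. The bundle $X_{1/n}$ is empty with probability $(1-1/n)^{n-1}$, which is below $q$ for large $n$. Every share is then $1$, but some agent gets nothing.
\end{proof}

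For the prefix share there is no gap. The constant $1$ in Theorem~\ref{thm:prefix} is optimal for every $n$: the down-sets $\{S:|S|<k_i\}$ with $\sum_ik_i=m+1$ have measures summing to $1$ and admit no allocation. The next theorem gives a stronger statement, which applies to each valuation separately.

\begin{theorem}\label{thm:undominated}
Let $s$ be a universally feasible share with $s(v,b)\ge\ps(v,b)$ for all $v$ and $b$. Then $\P[v(X)<s(v,b)]\le b$ for all $v$ and $b$. Consequently $s(v,b)=\ps(v,b)$, unless $b$ is one of the finitely many numbers $\P[v(X)\le t]$.
\end{theorem}

The idea is to match an agent who is promised too much against an opponent who is satisfied exactly when the agent is not.

\begin{proof}
Let $\D=\{S:v(S)<s(v,b)\}$ and suppose that $\Lambda(\D)>b$. Then $b<1$, and feasibility implies $M\notin\D$. Add a second agent with entitlement $1-b$, whose value $v'(T)$ is $1$ if $M\setminus T\in\D$ and $0$ otherwise. This valuation is monotone and $v'(\emptyset)=0$.

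Since $\Lambda$ is invariant under taking complements, $\P[v'(X)=0]=1-\Lambda(\D)<1-b$. Hence $s(v',1-b)\ge\ps(v',1-b)=1$. Any allocation that gives the second agent her share leaves the first with a bundle in $\D$, a contradiction.

For the last claim, if $s(v,b)>\ps(v,b)$, then $b\le\P[v(X)\le\ps(v,b)]\le\P[v(X)<s(v,b)]\le b$.
\end{proof}

Finally, Theorem~\ref{thm:quantile} replaces a lottery by a single allocation when each agent has the same chance at every good. One might hope to do this for any lottery that assigns the goods independently. This is not possible.

\begin{theorem}\label{thm:itemwise}
For every $q>0$, there are down-sets $\D_i$ and a lottery that assigns each good independently and uniformly to one of two specified agents, such that each agent rejects her bundle with probability below $q$, but in every allocation some agent rejects her bundle.
\end{theorem}

\begin{proof}
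There are agents $0,1,\dots,K$ and disjoint blocks $M_1,\dots,M_K$ of $L$ goods each. The lottery gives each good of $M_k$ to agent $0$ or agent $k$. Agent $k\ge1$ accepts any bundle that meets $M_k$, and agent $0$ accepts any bundle that contains a whole block. The rejection probabilities are $2^{-L}$ and $(1-2^{-L})^K$. Both are below $q$ if we choose first $L$ and then $K$ large. If agent $0$ receives the block $M_k$, then agent $k$ rejects her bundle.
\end{proof}

\section{Algorithm for the Prefix Share}\label{sec:algo}

In this section, we find the allocation of Theorem~\ref{thm:prefix} efficiently. The bids and the potential appear only in the analysis. The algorithm only asks agents whether they accept their current bundles.

\begin{definition}[Random transfers]
Start from any allocation. While some agent rejects her bundle, pick any such agent $i$, choose a good uniformly at random from $M\setminus A_i$, and move it to $i$.
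\end{definition}

\begin{theorem}\label{thm:algo}
Let $\D_1,\dots,\D_n$ be down-sets with $\sum_i\Lambda(\D_i)\le1-\epsilon$, where $\epsilon>0$. For every starting allocation and every rule for picking the agent, the expected number of transfers is at most $mH_m/\epsilon$.
\end{theorem}

\begin{proof}
Suppose that agent $i$ is picked. Her bundle is not $M$, since $M\notin\D_i$. By Lemmas~\ref{lem:bids} and~\ref{lem:potential}, the changes in $\sum_k\Phi_k(A_k)$ caused by her possible transfers add up to
\[
\sum_{j\notin A_i}\beta^i_j(A_i)-\sum_{k\ne i}\sum_{j\in A_k}\beta^k_j(A_k)\ge1-\theta_i-\sum_{k\ne i}\theta_k\ge\epsilon .
\]
Each transfer therefore raises the potential by at least $\epsilon/m$ in expectation, given the past. The potential stays in $[0,H_m]$. If $T$ is the number of transfers, then $\frac{\epsilon}{m}\E[\min\{T,t\}]\le H_m$ for every $t$, and we let $t\to\infty$.
\end{proof}

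\begin{remark}
The shares can be estimated with value queries. Fix $\epsilon,\delta\in(0,1)$. Agent $i$ evaluates $O\big(\log(2n/\delta)/(\epsilon^2b_i)\big)$ independent samples of $X$ and lets $z_i$ be their empirical $(1-\epsilon/2)b_i$-quantile. By Chernoff bounds, with probability at least $1-\delta$, every agent has
\[
\ps\big(v_i,(1-\epsilon)b_i\big)\le z_i\le\ps\big(v_i,(1-\epsilon/4)b_i\big).
\]
On this event, the bundles of value below $z_i$ have measure less than $(1-\epsilon/4)b_i$. Random transfers then give every agent value at least $z_i$ after at most $4mH_m/\epsilon$ steps in expectation.
\end{remark}

\section{Conclusion}

We have shown that agents with arbitrary monotone valuations and arbitrary entitlements can be given explicit guarantees that compare their bundles with random ones. The prefix share is feasible, self-maximizing, undominated up to ties, and easy to approximate and allocate. A constant quantile of the lottery that follows the entitlements is also feasible. Both proofs separate the case in which a budget is exhausted from the case in which it is not.

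Two questions remain. Is the best constant in Theorem~\ref{thm:quantile} equal to $1/e$ for every vector of entitlements, or can unequal entitlements force a smaller one? And is there a process as simple as random transfers that finds the allocation of that theorem?

\appendix
\section{Calculations for the Proof of Lemma~\ref{lem:step}}\label{sec:calc}

We first prove \eqref{eq:V}. Since $1-p_k\le1$,
\[
V_i\ge\frac{p_i}{1-p_i}\sum_{k\ne i}p_k=p_i .
\]
For the second inequality, let $e_2=\sum_{l<l'}p_lp_{l'}$ and fix $i\ne k$. The product
\[
(1-p_i)(1-p_k)=\sum_{l\ne i}\sum_{l'\ne k}p_lp_{l'}
\]
contains every unordered pair of distinct indices in at least one of its two orders, so it is at least $e_2$. Summing over ordered pairs gives $\sum_iV_i\le\sum_i\sum_{k\ne i}p_ip_k/e_2=2$.

We now prove \eqref{eq:taylor}. We have $\psi'(q)=\max\{0,\ln(q/a)\}\le\ln10^8<19$. For $x>0$, let
\[
\varphi_x(y)=y\ln(y/x)-y+x ,
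\]
with $0\ln0=0$. This function is non-negative, and $\ln u\le u-1$ gives $\varphi_x(y)\le(y-x)^2/x$. If $q\ge a$, then
\[
\psi(y)\le\varphi_a(y)=\psi(q)+\psi'(q)(y-q)+\varphi_q(y),
\]
and the claim follows. If $q<a$, then $\psi(q)=\psi'(q)=0$. In this case either $y\le a$ and $\psi(y)=0$, or $y>a$ and $\psi(y)\le(y-a)^2/a\le(y-q)^2/a$.

\end{document}
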